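\documentclass[11pt]{article}

\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\side}{\operatorname{side}}

\title{A Local Decoder for the Toric Code with Exponential Lifetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a finite-state, nearest-neighbor cellular automaton that corrects the $L\times L$ toric code in real time, under both data and measurement errors. For any fixed $\eps>0$ and any noise rate $p$ below a constant $p_0(\eps)$, it fails within $T$ rounds with probability at most $T(p/p_0)^{(1/2-\eps)L}$. The lifetimes previously proved for local decoders of this code, from Harrington (2004) to Lake (2025), have the form $\exp(L^\beta)$ with $\beta<1$. No decoder, local or not, can improve on the exponent $\lceil L/2\rceil$. The construction adapts the slow moat growth recently introduced by Ahmadian et al.\ for online matching with delays. It combines this with a compression rule that stores old moats in a constant number of bits per site and loses only a factor $1+\eps$ over all scales together.
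\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper concerns \emph{local decoding} of the toric code~\cite{kitaev,dklp}. Noise acts continually on an $L\times L$ array of qubits, and repeated, unreliable measurements report the endpoints of the error strings, called \emph{defects}. Each site has a small classical processor. In one round, a processor reads its own measurement, talks to its four neighbors, and may flip adjacent qubits. Together the processors must pair up the defects without ever completing a string around the torus. The time for which they manage this is the \emph{lifetime} of the memory.

A central computer that stores the last $\Theta(L)$ rounds and computes a minimum-weight matching achieves a lifetime exponential in $L$~\cite{dklp}. But its memory per qubit grows with $L$, and it relies on long-range communication. A local decoder uses the same hardware per qubit at every size. In exchange it faces an online problem. The partner of a defect may not have appeared yet, or news of it may still be in transit. Waiting uses up memory, and a hasty match lengthens an error string. The question is how much lifetime these constraints must cost.

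\paragraph{Main contributions}
Harrington~\cite{harrington} gave a hierarchical local decoder with polylogarithmically many bits per site and lifetime $\exp(\Omega(L^\beta))$ for a constant $\beta<1$. Balasubramanian, Davydova and Lake~\cite{bdl} obtained a bound of the same form with a hard-wired circuit that needs no reliable classical memory. Lake~\cite{lake} obtained it with a homogeneous decoder using polylogarithmically many bits per site, and proved that $\beta=1$ is false for that decoder. In the comparison in~\cite[Table~I]{lake}, only non-local matching reaches $\exp(\Omega(L))$. To our knowledge it has been open whether a local decoder can do so, even with polylogarithmic memory. We show that constant memory suffices.

\begin{theorem}[Main result]
\label{thm:main}
For every $\eps\in(0,1/4)$ there are constants $p_0>0$ and $L_0$, and one finite-state nearest-neighbor rule, with the following property. For each $L\ge L_0$ the rule has an initial configuration such that, under $T\ge1$ rounds of any $p$-bounded data and measurement noise with $p\le p_0$, the decoder fails with probability at most
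\[
 T\,(p/p_0)^{(1/2-\eps)L}.
\]
\end{theorem}

The exponent is optimal up to $\eps$, since every decoder can be made to fail with probability $(p/2)^{\lceil L/2\rceil}$ (Lemma~\ref{lem:lower}). As in~\cite{harrington,lake}, the classical processors are reliable. As in~\cite{harrington,bdl}, they are synchronous and a hierarchy is laid out in advance. Our constant $p_0$ is very small and our state space is very large, so the result is about asymptotics and makes no practical claim.

\paragraph{Extensions}
The same decoder has two further guarantees. The first is in the worst case, and says that it corrects errors up to almost half the code distance.

\begin{theorem}[Adversarial faults]
\label{thm:worst}
There is an absolute constant $D_0$ such that the decoder succeeds whenever every interval of $D_0L$ rounds contains fewer than $(1/2-\eps)L$ faults.
\end{theorem}

In these two theorems, success is judged after the noise has stopped and the automaton has finished its work, which takes $O(L)$ more rounds. A stricter test asks that the qubits alone carry the encoded state while the decoder is running. The lifetime remains exponential under this test.

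\begin{theorem}[Immediate readout]
\label{thm:readout}
Halt the decoder as soon as the noise stops and erase its memory. Measure all checks once without error and apply a minimum-weight correction. There are $\gamma,p_1>0$, depending only on $\eps$, such that for $p\le p_1$ this fails with probability at most $T(p/p_1)^{\gamma L}$.
\end{theorem}

\subsection{Key technical ideas}

The familiar obstacle for local decoders is a Cantor set~\cite{lake,paletta1d}. Remove slightly less than the middle third of an error string. A decoder that pairs nearest defects fills the gap back in. Iterating, it builds a string longer than $L/2$ out of roughly $L^{\log_3 2}$ faults. This is also the example of Reingold and Tarjan~\cite{rt} against greedy matching. For online matching with delays, Ahmadian, Chawla, Kumar, Purohit and Zhang~\cite{ackpz} overcome it by growing dual moats in space-time \emph{more slowly than time passes}, and by keeping matched requests in their moats. They then charge the work at each scale to a time window of that scale. We carry this approach over to decoding.

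\paragraph{A thought experiment}
Suppose the whole history were available. Grow a cube around each defect for as long as it contains an odd number of defects, and merge cubes that touch. An error string must leave every odd cube, so each growth step covers a new fault and adds $2$ to the side. A cube therefore cannot wrap around the torus unless there are about $L/2$ faults. This is the moat argument of Goemans and Williamson~\cite{gw}, as it appears in the union-find decoder~\cite{uf}. The Cantor set is harmless here, because a gap filled by mistake lies in an old moat and is later crossed for free.

Three things prevent an automaton from using this argument. First, a cube that reaches the present has unknown contents, and even a cube just behind the present is too wide to be surveyed in time. Second, the old moats of the last $L$ rounds take order $L$ bits per site. Rounding them at each scale with a constant-factor loss would bring back $L^\beta$. Third, a typical window of $L$ rounds has about $pL^3$ faults, so a worst-case bound of $L/2$ does not by itself bound the failure probability.

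\paragraph{Our approach}
Slow growth removes the first difficulty. A moat may reach size about $R$ only when its defect has age a large multiple of $R$. The moat, and everything that can influence it, then lies in the past light cone of one processor. Each growth step is taken with exact knowledge of the defects in the cube, and so it can be charged to a fault.

For the second difficulty, we replace the moats near a grid point by a single number, their total size. A growing cube that meets this \emph{record} lengthens by exactly that number, toward the side on which the record lies. The uncertainty in position is paid for once per growing cube, however many records it absorbs. Records of very small size are forgotten. At the $k$th scale, these operations lose a factor $1+O(1/k^2)$ and leave $\operatorname{poly}(k)$ bits in a block of side $\Theta(8^k)$. Both the loss and the memory per site are summable over $k$.

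For the third difficulty, we prove the accounting inequality for every region of space-time separately (Theorem~\ref{thm:local}). Tracing a failure down through the scales then yields $w\ge(1/2-\eps)L$ faults that can be described with $O_\eps(w)$ bits. A union bound finishes the proof.

We leave open whether an exponential lifetime is possible for this code with noisy classical processors, or from a translation-invariant initial configuration.

\subsection{Related work}

\paragraph{Local decoders}
Hierarchies of processors come from G\'acs~\cite{gacs} and Harrington~\cite{harrington}, and our hardware layout is of their kind. The field-based decoders of Herold et al.~\cite{herold} need a classical speed that grows with $L$. Simple rules with good numerical performance appear in~\cite{paletta1d,paletta2d,winter}. Selub, Bhardwaj and Lake~\cite{sbl} extend local decoding to a two-dimensional fault-tolerant architecture, with reliable classical processing and a global clock. We are not aware of an $\exp(\Omega(L))$ bound from any of these constructions. D\"unnweber, Styliaris and Trivedi~\cite{dst} address a different restriction, giving a two-dimensional memory in which every operation may fail.

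\paragraph{Moats and soft information}
Delfosse and Nickerson~\cite{uf} showed that the non-local union-find decoder corrects up to half the distance. Yoshida, Lake and Yamasaki~\cite{yly} proved that it has a threshold. Hutter, Loss and Wootton~\cite{hlw} used old clusters as shortcuts in order to resist Cantor-like errors. Passing reliability information between scales goes back to Forney~\cite{forney}, and to Duclos-Cianci and Poulin~\cite{dcp} for the toric code. Merging balls so that their sizes add is the vortex-ball construction of Jerrard~\cite{jerrard} and Sandier~\cite{sandier}. Our scale-by-scale count of fault sets is in the style of Fr\"ohlich and Spencer~\cite{fs}.

\paragraph{Matching with delays}
Slow growth gives an $O(\log n)$-competitive deterministic algorithm for matching $n$ requests with delays~\cite{ackpz}. Kuo~\cite{kuo} has since proved the same ratio in the bipartite case. These algorithms are centralized and keep their whole history. We borrow the method of~\cite{ackpz}, but our proofs do not depend on its theorems.

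\subsection{Organization}
Section~\ref{sec:background} defines the model. Section~\ref{sec:algorithm} describes the decoder as an algorithm on space-time, and Section~\ref{sec:analysis} proves Theorems~\ref{thm:main} and~\ref{thm:worst}. Appendix~\ref{app:automaton} implements the algorithm as an automaton, and Appendix~\ref{app:readout} proves Theorem~\ref{thm:readout}. Table~\ref{tab:notation} collects the notation.

\section{Background}
\label{sec:background}

The toric code has a qubit on each edge of the grid $\bbT=\bbZ_L^2$. We treat bit flips. Phase flips are handled by a second copy of the decoder on the dual grid, which at most doubles the failure probability. A \emph{chain} is a finite set of edges, and chains are added modulo $2$. The boundary $\partial Z$ of a chain $Z$ is its set of odd-degree vertices, and $Z$ is a \emph{cycle} if $\partial Z=\emptyset$. The check at a vertex measures whether that vertex is in the boundary of the set of flipped qubits. Initially no qubit is flipped.

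\paragraph{The time-expanded lattice.}
Let $\Lambda=\bbZ_L^2\times\bbZ$ be the cubic lattice whose third coordinate is time. Distances are in $\ell_\infty$, and $A^{+d}$ is the set of points within distance $d$ of $A$. A \emph{cube} with corner $a$ and side $c$ is the image in $\Lambda$ of the vertices and edges of $a+[0,c]^3\subseteq\bbZ^3$.

A horizontal edge in layer $t$ represents a qubit error just before round $t$. A vertical edge between layers $t$ and $t+1$ represents a wrong measurement in round $t$. Let $E$ be the chain of all errors. A point $(v,t)$ is a \emph{defect} if the outcome at $v$ changes between rounds $t-1$ and $t$, after discounting the decoder's own flips. The set of defects is $\partial E$. The net error on the qubits is $\pi(E)$, where $\pi$ discards vertical edges and adds up the layers.

In $\bbT$ or $\Lambda$, the \emph{slab} $(i,j)$ consists of the edges along which coordinate $i$ changes between $j$ and $j+1$. For a cycle, the parity of the number of its edges in slab $(i,j)$ does not depend on $j$. The cycle is \emph{trivial} if this parity is even for $i=1,2$. The map $\pi$ preserves triviality, and the trivial cycles of $\bbT$ are exactly the sets of flips that fix every encoded state.

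The \emph{width} of an edge set is the maximum, over the three axes, of the number of slabs of that axis that it meets. Width is monotone and subadditive, and a cube of side $c$ has width at most $c$. A path whose ends are at distance $d$ has width at least $d$. A nontrivial cycle meets all $L$ slabs of some spatial axis, so it has width at least $L$ and diameter at least $\lfloor L/2\rfloor$.

\paragraph{Noise and decoders.}
The noise is a random set $F\subseteq\bbZ_L^2\times\{1,\dots,T\}$ of \emph{faults}, together with an arbitrary chain $E$ contained in the union of the unit cubes with corners in $F$. It is \emph{$p$-bounded} if
\[
 \Pr[W\subseteq F]\le p^{|W|}\qquad\text{for every set }W.
\]
For example, independent qubit and measurement errors of rate $p/3$ are $p$-bounded. The model also allows correlated errors, such as the diagonal ones produced by measurement circuits. A failed correction counts as a qubit error.

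A \emph{local decoder} has a state from a fixed finite set at each vertex of $\bbT$. In each round, a vertex learns whether it is a defect and reads the states of its four neighbors. It then updates its state and flips some incident qubits, according to a rule that is the same at all vertices and for all $L$. The initial states may depend on $L$ and on the vertex. The decoder \emph{succeeds} if it makes no flip after round $T+O(L)$ and the sum of $\pi(E)$ and all its flips is a trivial cycle.

The following standard bound applies to all decoders, local or not.

\begin{lemma}
\label{lem:lower}
For $p\le1/2$ there is a $p$-bounded noise under which every decoder fails with probability at least $(p/2)^{\lceil L/2\rceil}$.
\end{lemma}
\begin{proof}
Flip each edge of one straight loop around the torus independently with probability $p$. A set of $\lceil L/2\rceil$ of these edges and its complement in the loop have the same boundary and a nontrivial sum. The decoder cannot succeed on both, and each has probability at least $(p/2)^{\lceil L/2\rceil}$.
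\end{proof}

Throughout, $O(\cdot)$ hides absolute constants and $O_\eps(\cdot)$ hides constants depending on $\eps$.

\section{Algorithm for local decoding}
\label{sec:algorithm}

The algorithm works in levels $k=0,\dots,K$ and builds a correction chain $C$ in $\Lambda$. Each level first grows moats and matches defects. It then compresses the moats and hands them, with the remaining defects, to the next level. We describe the levels one after another on the whole of $\Lambda$. In the automaton they run concurrently, with level $k$ trailing the present by a time proportional to its scale.

\paragraph{Scales and cells}
Let $M\ge8$ be an even integer, sufficiently large in terms of $\eps$. Define
\[
 R_k=8^kM^8,\quad m_k=(M+k)^2,\quad s_k=\lfloor R_k/m_k\rfloor,\quad \theta_k=R_k/m_k^4,\quad
 \sigma_0=0,\quad \sigma_{k+1}=\sigma_k+2s_k.
\]
Let $K$ be the largest $k$ with $R_k\le(1-\eps)L$. The size limit at level $k$ is $r_k=R_k$ for $k<K$, and $r_K=\lfloor(1-\eps)L\rfloor$. Thus $R_k\le r_k<8R_k$. We have $\theta_0=1$, $\theta_{k+1}\ge2\theta_k$ and $m_{k+1}\le2m_k$. So for $M$ and $L$ large enough,
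\begin{equation}
\label{eq:params}
 2^k\le\theta_k\le s_k,\qquad \sigma_k\le R_k/m_k,\qquad \sigma_{k+1}\le 3R_k/m_k,\qquad r_k+\sigma_k<L .
\end{equation}

Cut each spatial axis at the points $jR_k$ with $0\le j<\lfloor L/R_k\rfloor$. This divides $\bbT$ into \emph{level-$k$ blocks} with sides in $[R_k,2R_k)$. A \emph{level-$k$ cell} is a block times an interval $[jR_k,(j+1)R_k)$ of rounds, where $j\in\bbZ$. The cells of successive levels are nested. Color the level-$k$ cells with $O(1)$ colors so that distinct cells of one color are more than $64R_k$ apart. To do so, color the blocks greedily and pair the block's color with $j\bmod 70$.

\paragraph{Slow dual growth}
The input to level $k$ is a set $X_k$ of defects and a collection of \emph{records}. A record $(a,c)$ has a location $a\in\Lambda$ and an integer weight $c\ge0$. Its \emph{box} at level $k$ is the cube $a+[0,c+\sigma_k]^3$. Input records have weight at most $R_k$. Level $0$ starts with $X_0=\partial E$ and no records.

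All defects of $X_k$ are initially \emph{pending}. We visit the cells in order of color, and the defects of each cell in lexicographic order. Each defect $x$ that is still pending at its turn runs one \emph{episode} (Algorithm~\ref{alg:episode}), after which it is no longer pending.

\begin{algorithm}[ht]
\caption{Episode of a pending defect $x$ at level $k$}
\label{alg:episode}
\begin{algorithmic}
\State $B\gets x+[0,\sigma_k]^3$.
\Loop
 \If{$\side(B)\ge r_k$}
  \State Declare $x$ an \emph{anchor} and exit the loop.
 \ElsIf{$B$ contains another pending defect $y$, or meets the cube of a host with anchor $y$}
  \State \emph{Move} $x$ to $y$ and exit the loop.
 \ElsIf{$B$ meets the box of a record $(a,c)$ that is not a host}
  \State For each axis $i$, let $c_i^-$ and $c_i^+$ be the lengths of $[a_i,a_i+c]$ below and above $x_i$.
  \State Push the lower $i$th face of $B$ out by $c_i^-$ and the upper one by $c_i^+$.
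  \State Delete the record. \Comment{absorption}
 \Else
  \State Push all six faces of $B$ out by $1$. \Comment{growth step}
 \EndIf
\EndLoop
\State Create a record whose location and weight are the corner and side of $\widehat B:=B^{+\sigma_k}$.
\State If $x$ is an anchor, call this record a \emph{host}, with cube $\widehat B$ and anchor $x$.
\end{algorithmic}
\end{algorithm}

To \emph{move} $x$ to $y$ is to add to $C$ a path from $x$ to $y$ inside $B$, or inside the union of $B$ and the host's cube. This removes the defect at $x$ and toggles the presence of a defect at $y$. A pending defect $y$ therefore disappears. An anchor may be toggled many times, and it remains an anchor throughout the level. We let $X_{k+1}$ be the set of anchors that hold a defect after all episodes.

\paragraph{Compression}
For $k<K$, Algorithm~\ref{alg:compress} produces the input records of level $k+1$. It treats hosts like all other records.

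\begin{algorithm}[ht]
\caption{Compression in a level-$k$ cell $Q$}
\label{alg:compress}
\begin{algorithmic}
\State Lay a grid of spacing $s_k$ on $Q$, starting at its lowest corner.
\State Round the location of each record in $Q$ down to the grid.
\For{each grid point $a$ that receives records, of total weight $c$}
 \State If $c\ge\theta_k$, output the record $(a,\min\{c,R_{k+1}\})$. Otherwise \emph{forget} these records.
\EndFor
\end{algorithmic}
\end{algorithm}

\paragraph{Lifting and timing conventions}
An episode takes place in $\bbZ^3$, with all other data repeated periodically in space. It uses the copy of a defect, cube or box that meets $B$. Ties are broken lexicographically by position relative to $x$, and then by weight. The next proposition, proved in Appendix~\ref{app:automaton}, says that the algorithm can be run locally with a lag of $O(R_k)$ at level $k$.

\begin{proposition}
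\label{prop:automaton}
There is a local decoder, whose rule depends only on $\eps$, with the following properties.
\begin{enumerate}
\item Each flip is made within space-time distance $O(R_k)$ of a point of $X_k$, for some $k\le K$.
\item If $X_{K+1}=\emptyset$, the sum of all flips differs from $\pi(C)$ by a trivial cycle.
\end{enumerate}
\end{proposition}

Since $X_k\subseteq X_0$, all flips end by round $T+O(L)$. Hence the decoder succeeds whenever $X_{K+1}=\emptyset$ and the cycle $E+C$ is trivial.

\section{Failure probability analysis}
\label{sec:analysis}

Fix $F$ and $E$. Everything is deterministic until the final union bound.

\subsection{Structural properties}

\begin{lemma}
\label{lem:geometry}
The following hold at level $k$, where $\sigma=\sigma_k$.
\begin{enumerate}
\item \emph{(Weight)} The set $B$ is always a cube. An episode that makes $Y$ growth steps and absorbs total weight $w$ creates a record of weight $3\sigma+2Y+w$.
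\item \emph{(Containment)} From the moment a record is absorbed, its box lies in $B^{+\sigma}$.
\item \emph{(Range)} Hosts have weight between $r_k$ and $3r_k$. Other records have weight at most $r_k+2\sigma$. An episode depends on and changes only data located within $32R_k$ of its defect.
\item \emph{(Separation)} Distinct anchors are more than $\sigma$ apart.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 holds because $c_i^-+c_i^+=c$ on every axis.

For part 2, fix an axis and drop its index. Before the absorption, $B$ spans an interval $[\ell,u]\ni x$ that meets $[a,a+c+\sigma]$. If $a\ge x$, then $u+c^+=u+c\ge a+c$. If $a<x$, then $u+c^+\ge x+c^+\ge a+c$. Similarly, if $a+c\le x$, then $\ell-c^-=\ell-c\le a+\sigma$, and otherwise $\ell-c^-\le x-c^-\le a$. So the box protrudes by at most $\sigma$ on each side, and $B$ only grows afterwards.

For part 3, use induction on the episodes. Input records have weight at most $r_k$. An episode that creates no host ends with $\side(B)<r_k$. One that creates a host has $\side(B)<r_k$ before its last step, which adds at most $r_k+2\sigma$. The host's weight is thus at most $2r_k+4\sigma\le3r_k$. The episode compares $B$ with other data only while $\side(B)<r_k$, and the cubes and boxes it tests have side at most $3r_k$. All relevant data are therefore within $4r_k\le32R_k$ of $x$.

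For part 4, the cube of a host contains every point within $\sigma$ of its anchor. A later episode of a defect at such a point moves it at once.
\end{proof}

By part 3, episodes in different cells of the same color do not interact, so the order of those cells is irrelevant.

The analysis tracks some information that the decoder does not have. A \emph{ghost} $(a,h)$, with location $a$ and weight $h$, stands for an unspent fault or a forgotten group of records. Each record and each ghost has an edge set called its \emph{shadow}. We also keep a chain $Z$ that represents the remaining error. These evolve as follows.

\begin{itemize}
\item \emph{Initially,} $Z=E$, and each fault $a$ is a ghost $(a,1)$ whose shadow is its unit cube.
\item \emph{In an episode,} any path added to $C$ is also added to $Z$. The new record's shadow is the whole cube $\widehat B$. If there was a growth step, let $B^*$ be the cube just before the last one. We delete every ghost whose shadow has a vertex in $B^*$, and say that it is \emph{spent}.
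\item \emph{In compression,} the records sent to one grid point $a$ pool their shadows. The union becomes the shadow of the output record or, if they are forgotten, of a new ghost $(a,c)$. We then remove from $Z$ every connected component that has no defect and has diameter less than $R_k$. Finally, we delete every ghost whose shadow shares no edge with $Z$.
\end{itemize}

\begin{proposition}
\label{prop:invariants}
At the start of level $k$ and after each of its episodes:
\begin{enumerate}
\item \emph{(Residual)} $E+C+Z$ is a trivial cycle. In particular, $\partial Z$ is the current set of defects.
\item \emph{(Cover)} Every edge of $Z$ lies in a shadow.
\item \emph{(Records)} The shadow of a record $(a,c)$ lies in its box and has width at most $c$.
\item \emph{(Ghosts)} The shadow of a ghost $(a,h)$ lies in $a+[0,\sigma_k+1]^3$ and has width at most $h$.
\end{enumerate}
\end{proposition}
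\begin{proof}
All four statements hold initially. In an episode, only the second needs an argument. Absorbed shadows lie in $\widehat B$ by Lemma~\ref{lem:geometry}(2). Spent shadows lie within $\sigma_k+1$ of $B^*$, and hence in $\widehat B$, because a growth step follows $B^*$. The new path lies in $\widehat B$ and the shadow of a host.

Now consider compression at a grid point $a$. A constituent of weight $c'$ has its shadow in $a+[0,c'+\sigma_k+s_k]^3$, where $c'\le\min\{c,3R_k\}$. So the union lies in the new box. Its width is at most $c$ by subadditivity, and also at most $3R_k+\sigma_k+s_k\le R_{k+1}$. If the records are forgotten, then $c'<\theta_k\le s_k$, so the union lies in $a+[0,\sigma_{k+1}]^3$. Each component removed from $Z$ is a cycle of diameter less than $R_k\le L/8$, and so is trivial. The ghosts deleted afterwards cover no edge of $Z$.
\end{proof}

Together with Lemma~\ref{lem:geometry}(3), this shows that at level $k$ every shadow lies within $3r_k$ of the location of its record or ghost.

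\subsection{From local dual charging to a global failure bound}

An \emph{item} at level $k$ is a record, a ghost or a pending defect. Its \emph{potential} is
\[
 c\ \text{ for a record }(a,c),\qquad 2h\ \text{ for a ghost }(a,h),\qquad 3\sigma_k\ \text{ for a pending defect}.
\]
For $A\subseteq\Lambda$, let $\Phi_k(A)$ be the total potential of the items located in $A$ at the start of level $k$. Let $\Psi_k(A)$ be the same total after the episodes of level $k$ and before compression. Since $\sigma_0=0$,
\begin{equation}
\label{eq:base}
 \Phi_0(A)=2|F\cap A|.
\end{equation}
The next theorem says that potential is almost conserved in every region, and that nothing survives to a new level unless there is substantial potential nearby.

\begin{theorem}
\label{thm:local}
There is an absolute constant $D\ge1$ such that the following hold for all $A\subseteq\Lambda$.
\begin{enumerate}
\item For $k\le K$, we have $\Psi_k(A)\le\Phi_k(A^{+DR_k})$.
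\item For $k<K$, we have $\Phi_{k+1}(A)\le(1+D/m_k)\,\Phi_k(A^{+DR_k})$.
\item For $k<K$, if level $k+1$ starts with an item at $z$, then $\Phi_k(\{z\}^{+DR_k})\ge\theta_k$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:local}. We first derive the main results from it. As $D$ does not depend on $M$, and $\sum_k1/m_k\le1/(M-1)$, we may take $M$ so large that
\begin{equation}
\label{eq:product}
 \prod_{k\ge0}(1+D/m_k)\le1+\eps.
\end{equation}
We also take $L\ge1/\eps^2$, so that
\begin{equation}
\label{eq:half}
 r_K\ge(1-\eps)L-1\ge2(1+\eps)(1/2-\eps)L.
\end{equation}

\begin{lemma}
\label{lem:top}
If the decoder fails, there is an interval $I$ of $O(L)$ rounds with $\Phi_K(\bbT\times I)\ge r_K$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:local}(1) it suffices to prove this for $\Psi_K$. If level $K$ creates a host, its weight is at least $r_K$ and we are done. Otherwise $X_{K+1}=\emptyset$, so $E+C$ is a nontrivial cycle. Then some component of the final chain $Z$ is a nontrivial cycle too.

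If this component lies within $L+1$ consecutive layers, let $P$ be the whole component. If not, follow a path in it from an earliest vertex until the time has increased by $L$, and let $P$ be that path. In both cases $P$ lies within $L+1$ layers and has width at least $L$. By Proposition~\ref{prop:invariants}, the items whose shadows cover $P$ have total potential at least $L$. They are located within $3L$ of $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:worst}]
Suppose the decoder fails, and take $I$ from Lemma~\ref{lem:top}. Apply Theorem~\ref{thm:local}(2) repeatedly, using $\sum_{k<K}R_k\le R_K$, \eqref{eq:base} and~\eqref{eq:product}. This gives
\[
 r_K\le2(1+\eps)\,\bigl|F\cap(\bbT\times I)^{+DR_K}\bigr|.
\]
By~\eqref{eq:half}, an interval of $O(L)$ rounds contains at least $(1/2-\eps)L$ faults.
\end{proof}

For random noise we must keep only the faults that matter, and show that there are few ways to choose them. We identify a set of cells with its union when we evaluate a potential or take a neighborhood.

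\begin{lemma}
\label{lem:witness}
There is a constant $H=H(\eps)\ge2$ with the following property. Every finite set $\cA$ of level-$k$ cells has a family $\cW(\cA)$ of subsets of $\cA^{+DR_k}$, independent of the noise, such that:
\begin{enumerate}
\item at most $H^{w+|\cA|}$ members of $\cW(\cA)$ have size $w$;
\item for every $F$ and $E$, some $W\in\cW(\cA)$ satisfies $W\subseteq F$ and $2(1+\eps)|W|\ge\Phi_k(\cA)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $F$ and $E$, put $\cA_k=\cA$. For $j=k,\dots,1$, let $\cN_j$ consist of the cells of $\cA_j$ that contain an item at the start of level $j$. Let $\cA_{j-1}$ consist of the level-$(j-1)$ cells that meet $\cN_j^{+DR_{j-1}}$. Set $W=F\cap\cA_0$. Let $\cW(\cA)$ be the family of all sets $W$ that arise in this way. Each lies within $\sum_{j<k}(D+2)R_j\le DR_k$ of $\cA$.

By Theorem~\ref{thm:local}(2),
\[
 \Phi_j(\cA_j)=\Phi_j(\cN_j)\le(1+D/m_{j-1})\,\Phi_{j-1}(\cA_{j-1}).
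\]
Hence $\Phi_j(\cA_j)\le2(1+\eps)|W|$ for every $j$, which proves part 2.

Choose one item in each cell of $\cN_j$. The balls of radius $DR_{j-1}$ around these items lie in $\cA_{j-1}$, and each point is in $O(1)$ of them. Theorem~\ref{thm:local}(3) therefore gives
\[
 |\cN_j|\,\theta_{j-1}=O\bigl(\Phi_{j-1}(\cA_{j-1})\bigr)=O(|W|).
\]
Also $|\cA_{j-1}|=O(|\cN_j|)$ and $\theta_{j-1}\ge2^{j-1}$. Thus $\sum_{j<k}|\cA_j|=O(|W|)$.

Now encode $W$ as follows. For $j=k,\dots,1$, write one bit for each cell of $\cA_j$ to say whether it belongs to $\cN_j$. These bits determine $\cA_{j-1}$. Then write one bit for each point of $\cA_0$. The string determines $W$ and has length $O(R_0^3)\cdot(|W|+|\cA|)$, which proves part 1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let a \emph{window} be the set of all level-$K$ cells in $N$ consecutive time intervals. Since $L=O(R_K)$, we can choose the absolute constant $N$ so that the set $\bbT\times I$ of Lemma~\ref{lem:top} always lies in a window. A window has $O(1)$ cells.

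Let $w_0=(1/2-\eps)L$. By Lemmas~\ref{lem:top} and~\ref{lem:witness} and by~\eqref{eq:half}, a failure yields a window $\cA$ and a set $W\in\cW(\cA)$ with $W\subseteq F$ and $|W|\ge w_0$. As $W$ is nonempty, the window is within $DR_K$ of the rounds $1,\dots,T$. There are $O(T)$ such windows. For $Hp\le1/2$ we obtain
\[
 \Pr[\text{failure}]\le O(T)\sum_{w\ge w_0}H^{w+O(1)}p^w\le O_\eps(T)\,(Hp)^{w_0}.
\]
Since $w_0\ge1$, the leading constant can be absorbed into $p_0$.
\end{proof}

\subsection{Local dual charging}
\label{sec:local}

It remains to prove Theorem~\ref{thm:local}. We show that episodes never increase the potential, and that compression increases it only by a small fraction of the potential nearby.

\subsubsection{Paying for growth}

The next lemma is the counterpart of dual feasibility. The decoder does not know where a shadow lies inside its box, but the split $c=c_i^-+c_i^+$ is safe wherever it lies.

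\begin{lemma}
\label{lem:pay}
An episode with $Y$ growth steps spends ghosts of total weight at least $Y$.
\end{lemma}
\begin{proof}
Assume $Y\ge1$. Let $x$ be the defect, let $\sigma=\sigma_k$, and take $Z$ as it was before the episode. Call a record \emph{early} if the episode absorbs it before its last growth step. At that step all three tests of Algorithm~\ref{alg:episode} failed. So $\side(B^*)<r_k$, and $B^*$ meets the shadow of no record other than the early ones. Moreover, $B^*$ contains no defect other than $x$, since every other defect is pending or lies in the cube of a host.

As $x\in\partial Z$, there is a path in $Z$ from $x$ to another defect. Lift it to $\bbZ^3$, and let $P$ be its initial part, up to and including the first edge that leaves $B^*$. Each edge of $P$ has an endpoint in $B^*$. It therefore lies in the shadow of an early record or of a spent ghost. In the first case it lies in the copy of the box that was absorbed. Indeed, that copy is within $\sigma$ of $B^*$, and $\side(B^*)+\sigma<L$, so no other copy meets $B^*$.

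Suppose $P$ leaves through the upper face on axis $i$. That face of $B^*$ is at coordinate
\[
 u=x_i+\sigma+(Y-1)+\sum_{\text{early}}c_i^+.
\]
So $P$ has an edge in slab $(i,j)$ for every $j$ with $x_i+\sigma\le j\le u$. There are $Y+\sum c_i^+$ such values of $j$, and they are distinct modulo $L$. The shadow of an early record $(a,c)$ has width at most $c$, and its box ends at $a_i+c+\sigma$. It thus supplies edges of $P$ in at most
\[
 \min\bigl\{c,\ \max\{0,\ a_i+c-x_i\}\bigr\}=c_i^+
\]
of these slabs. At least $Y$ slabs are left for the spent ghosts.

If $P$ leaves through the lower face, it meets the $Y+\sum c_i^-$ slabs immediately below $x_i$. An early record supplies edges in at most $\min\{c,\max\{0,x_i-a_i\}\}=c_i^-$ of them, and again $Y$ slabs are left. A ghost of weight $h$ meets at most $h$ slabs of one axis, so the lemma follows.
\end{proof}

\begin{lemma}
\label{lem:growth}
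For every $k\le K$ and every $A$, we have $\Psi_k(A)\le\Phi_k(A^{+O(R_k)})$.
\end{lemma}
\begin{proof}
Say that an episode \emph{consumes} its own pending defect, the records it absorbs and the ghosts it spends. By Lemmas~\ref{lem:geometry}(1) and~\ref{lem:pay}, the weight of the new record is at most the total potential consumed. No item is consumed twice. Unrolling the episodes, we assign to each final item a set of initial items with at least as much potential, and these sets are disjoint. An item that is never touched is assigned to itself.

It remains to bound the distance between an initial item and the final item to which it is assigned. They are linked by a sequence of episodes, each consuming the record created by the previous one. Everything an episode consumes or creates is within $32R_k$ of its defect, so consecutive defects in the sequence are within $64R_k$. Colors never decrease along the sequence, and consecutive episodes of equal color must be in the same cell. The sequence therefore visits at most one cell of each color. Its total displacement is $O(R_k)$.
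\end{proof}

\subsubsection{Paying for compression}

Passing to level $k+1$ adds potential in two ways. Surviving defects become pending again, and forgotten weight is counted twice once it becomes a ghost. Both happen only near a large potential.

\begin{lemma}
\label{lem:heavy}
Let $k<K$. If level $k+1$ starts with a defect or a ghost at $z$, then $\Psi_k(\{z\}^{+5R_k})\ge R_k/2$.
\end{lemma}
\begin{proof}
A defect of $X_{k+1}$ is the anchor of a host, which has weight at least $R_k$ and is located within $3R_k$ of it.

A surviving ghost has a vertex $v$ of $Z$ in its shadow, within $\sigma_{k+1}+1\le R_k$ of $z$. If a defect lies within $R_k$ of $v$, its host gives the bound. Otherwise the component of $Z$ containing $v$ has diameter at least $R_k$, because it was not removed. Follow a path in it from $v$ until the distance from $v$ first equals $R_k/2$. This path has width at least $R_k/2$. Before compression it was covered by the shadows of items located within $3R_k$ of it. These items have total potential at least $R_k/2$.
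\end{proof}

\begin{lemma}
\label{lem:compress}
For every $k<K$ and every $A$, we have $\Phi_{k+1}(A)\le(1+O(1/m_k))\,\Psi_k(A^{+5R_k})$.
\end{lemma}
\begin{proof}
Write $\Psi=\Psi_k(A^{+5R_k})$, and consider the items in $A$ at the start of level $k+1$. Rounding moves a record by less than $s_k$. So the weights of the records and the new ghosts, plus the potentials of the old ghosts, sum to at most $\Psi$. Two contributions remain.

Each defect contributes $3\sigma_{k+1}\le9R_k/m_k$. Distinct defects have distinct hosts, each of weight at least $R_k$ and located in $A^{+3R_k}$. The defects thus contribute at most $9\Psi/m_k$.

Each new ghost contributes its weight a second time, and this is less than $\theta_k$. A level-$k$ cell has $O(m_k^3)$ grid points, so its new ghosts contribute $O(m_k^3\theta_k)=O(R_k/m_k)$. Choose one new ghost located in $A$ from each cell that has one. The balls of radius $5R_k$ around the chosen ghosts cover each point $O(1)$ times. By Lemma~\ref{lem:heavy}, there are $O(\Psi/R_k)$ such cells. The new ghosts thus contribute $O(\Psi/m_k)$.
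\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Part 1 is Lemma~\ref{lem:growth}, and part 2 follows by combining it with Lemma~\ref{lem:compress}. For part 3, we claim that $\Psi_k(\{z\}^{+5R_k})\ge\theta_k$. For a defect or a ghost this follows from Lemma~\ref{lem:heavy}. For a record it follows from the test in Algorithm~\ref{alg:compress}. Now apply Lemma~\ref{lem:growth}.
\end{proof}

\paragraph{AI methodology.}
The construction, proofs and text of this paper were produced by an AI system. They have not been refereed or machine-checked.

\appendix

\begin{table}[htbp]
\centering
\small
\caption{Notation.}
\label{tab:notation}
\begin{tabular}{@{}ll@{}}
\toprule
\textbf{Symbol} & \textbf{Meaning}\\
\midrule
$\bbT,\ \Lambda,\ \pi$ & Torus, space-time lattice, and projection of chains\\
$A^{+d}$ & Points within $\ell_\infty$ distance $d$ of $A$\\
$F,\ E,\ C,\ Z$ & Faults, error chain, correction, and remaining error\\
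$R_k,\ r_k$ & Scale and size limit of level $k$\\
$m_k,\ s_k$ & Precision and grid spacing of compression\\
$\sigma_k,\ \theta_k$ & Uncertainty in position, and threshold for forgetting\\
$X_k$ & Defects entering level $k$\\
$B,\ B^*,\ \widehat B$ & Cube of an episode: current, before the last growth step, and padded final\\
$\Phi_k,\ \Psi_k$ & Potential before and after the episodes of level $k$\\
\bottomrule
\end{tabular}
\end{table}

\section{Implementation as a cellular automaton}
\label{app:automaton}

We prove Proposition~\ref{prop:automaton}. Level $k$ has $R_k$ rounds and a block of side at least $R_k$ in which to process each cell, and it needs only $\operatorname{poly}(k)$ time and space.

\paragraph{The work of one cell}
Cells of levels $0$ and $1$ hold $O_\eps(1)$ input bits. For $k\ge2$, a level-$k$ cell receives $O(m_k^3)$ records, at most one per grid point of level $k-1$. It also receives $O(m_k^3)$ defects, because by Lemma~\ref{lem:geometry}(4) they are more than $\sigma_{k-1}=\Omega(R_k/m_k)$ apart. We write coordinates relative to the cell, in $O(\log R_k)$ bits. The input of a cell thus fits in $n_k=O_\eps((k+1)^7)$ bits.

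The \emph{output} of a cell consists of its compressed records, its surviving defects, and the lifted endpoints of the moves made by its defects. By Lemma~\ref{lem:geometry}(3), processing one color carries information a distance $O(R_k)$. There are $O(1)$ colors. So the output is determined by the inputs of the $O(1)$ cells within distance $O(R_k)$, and it can be found by simulating the episodes there.

This simulation takes $\operatorname{poly}(n_k)$ time on a fixed Turing machine. There are $O(n_k)$ episodes and absorptions. A run of consecutive growth steps is executed at once. Its length is the minimum of $\lceil(r_k-\side(B))/2\rceil$ and the distances from $B$ to the other pending defects, the host cubes and the non-host boxes. The machine is given the parameters of its level, and the sizes, colors and adjacencies of the nearby blocks. These take $O(\log R_k)$ bits.

\paragraph{Layout}
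The rows and columns with coordinates $jR_k+2^k$, for $0\le j<\lfloor L/R_k\rfloor$, are reserved for level $k$. Since $2^{k+1}$ divides $R_k$, these coordinates are odd multiples of $2^k$. No row or column is therefore reserved for two levels. Each level-$k$ block contains one crossing of a level-$k$ row and column, its \emph{hub}.

A \emph{wire} is a path of sites that passes symbols along at unit speed. Adjacent level-$k$ hubs are joined by wires along their rows and columns. Each level-$k$ hub with $k<K$ also has a wire to the hub of its parent block. This wire runs along its own row and then along the parent's column, inside the parent block. A parent has $O(1)$ children, so each site lies on $O(1)$ of these wires. Finally, every site has a wire to its level-$0$ hub inside its block, which adds $O_\eps(1)$ wires per site.

A hub uses the next $R_k/2$ sites of its row for three purposes. They hold its Turing machine tape, buffers for its wires, and a clock. The clock is a signal that bounces between two marks with period $R_k$. All routes, marks and parameters are written in the initial configuration, using $O_\eps(1)$ bits per site.

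\paragraph{Schedule}
Hubs work as a pipeline, with messages padded to a fixed length. In each period a hub assembles the input of one new cell from its children. It relays the inputs of $O(1)$ cells to its neighbors. It computes the output of one older cell, whose whole neighborhood has now arrived, and sends the surviving defects and the records to its parent.

There is a $k_0=k_0(\eps)$ such that, for $k\ge k_0$, the $\operatorname{poly}(n_k)$ time and space needed per period are below $R_k/2$. For $k<k_0$, all of a hub's data have size $O_\eps(1)$. We then store them in one site, widen the wires to carry a whole message per round, and compute by table lookup. In both cases the state set and the rule depend only on $\eps$.

A level-$k$ wire has length $O(R_k)$, and a cell needs inputs from only $O(R_k)$ rounds into its future. So level $k$ adds a fixed delay of $O(R_k)$ rounds, and a hub holds the data of $O(1)$ cells at a time. A level-$k$ cell is finished $\sum_{j\le k}O(R_j)=O(R_k)$ rounds after it ends. Initially all pipelines hold empty cells, as though the automaton had been running without defects.

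\paragraph{Applying the correction}
A \emph{pulse} along a wire flips every qubit on that wire. Pulses are sent in three situations.
\begin{enumerate}
\item[(a)] Each defect of $X_0$ sends a pulse from its site to its level-$0$ hub.
\item[(b)] When $x$ moves to $y$ at level $k$, pulses follow a route of $O(1)$ level-$k$ wires. The route is chosen so that its lift joins the hubs of the lifted endpoints of the move.
\item[(c)] Each defect of $X_{k+1}$, for $k<K$, sends a pulse from its level-$k$ hub to the parent hub.
\end{enumerate}
For a given cell and wire, only the parity of the number of pulses in (b) and (c) matters. So a cell issues $O(1)$ one-bit requests, which are relayed to nearby hubs like its other data. This proves part 1 of the proposition.

For part 2, write $\equiv$ for equality up to a trivial cycle. Two paths in $\bbZ^2$ with the same endpoints have equivalent images in $\bbT$. Let $\tau_k(x)$ be a path from the site of $x$ to its level-$k$ hub inside their block, and let $\tau_k(X)=\sum_{x\in X}\tau_k(x)$. The pulses for a move from $x$ to $y$ along a path $P$ are equivalent to $\pi(P)+\tau_k(x)+\tau_k(y)$. Let $C_k$ be the sum of the paths of level $k$, so that $\partial C_k=X_k+X_{k+1}$. The pulses of types (a), (b) and (c) then add up to
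\[
 \tau_0(X_0)+\sum_{k\le K}\bigl(\pi(C_k)+\tau_k(X_k)+\tau_k(X_{k+1})\bigr)
 +\sum_{k<K}\bigl(\tau_k(X_{k+1})+\tau_{k+1}(X_{k+1})\bigr)
\]
up to a trivial cycle. This sum telescopes to $\pi(C)+\tau_K(X_{K+1})$. When $X_{K+1}=\emptyset$, the sum of the flips is therefore $\equiv\pi(C)$. \qed

\section{Readout without the decoder's memory}
\label{app:readout}

We prove Theorem~\ref{thm:readout}. The error left on the qubits is covered by squares, and large squares are exponentially unlikely. The argument resembles Bomb\'in's treatment of errors confined to balls~\cite{bombin}.

The readout takes place after round $T+1$, the last layer that $E$ can touch. Let $f$ be the sum of the flips that the decoder would still make if it kept running. Outside the failure event of Theorem~\ref{thm:main}, the error on the qubits differs from $f$ by a trivial cycle. The readout applies a minimum-weight chain $g$ with $\partial g=\partial f$. We must bound the probability that $f+g$ is nontrivial.

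Fix a sufficiently large absolute integer $D_1\ge D+4$. For a level-$k$ cell $Q$, write $R(Q)=R_k$. Let $S(Q)\subseteq\bbT$ be the ball of radius $D_1R_k$ around its hub, and let $3S(Q)$ be the concentric ball of three times that radius. Call $Q$ \emph{late} if it meets the rounds $[T-D_1R_k,T+1]$. Call it \emph{busy} if it is late and contains a point of $X_k$. By Proposition~\ref{prop:automaton}(1), each edge of $f$ lies in $S(Q)$ for some busy $Q$.

\begin{lemma}
\label{lem:busy}
Let $Q_1,\dots,Q_n$ be cells whose balls $S(Q_j)$ are disjoint, and let $\rho=\sum_jR(Q_j)$. If $Hp\le1/2$, all of them are busy with probability at most $(2H^{28}p)^{\rho/R_0}$.
\end{lemma}
\begin{proof}
For a level-$k$ cell $Q$, let $\cA(Q)$ consist of $Q$ and the adjacent level-$k$ cells, at most $27$ in all. Suppose $Q$ is busy. If $k\ge1$, the host of its defect was compressed into a record of weight at least $R_k/8$ located in $\cA(Q)$. If $k=0$, then $\cA(Q)$ contains a fault. In both cases Lemma~\ref{lem:witness} gives a set $W\in\cW(\cA(Q))$ with $W\subseteq F$ and $|W|\ge R_k/R_0$.

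Every member of $\cW(\cA(Q))$ projects into $S(Q)$, so the sets obtained for different $Q_j$ are disjoint. A union bound over their choices gives
\[
 \prod_{j=1}^n\ \sum_{w\ge R(Q_j)/R_0}H^{w+27}p^w\ \le\ \prod_{j=1}^n(2H^{28}p)^{R(Q_j)/R_0}.\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:walk}
If $f+g$ is nontrivial, there are busy cells $Q_1,\dots,Q_n$ with disjoint balls $S(Q_j)$ such that $\rho=\sum_jR(Q_j)\ge L/(24D_1)$, and some walk of length at most $24D_1\rho$ meets $3S(Q_1),\dots,3S(Q_n)$ in order.
\end{lemma}
\begin{proof}
If some busy cell has $R(Q)\ge L/(24D_1)$, take it alone. Otherwise, scan the busy cells by decreasing level, and select each one whose ball is disjoint from those already selected. The ball of every busy cell then lies in $3S(Q)$ for some selected $Q$. Each such $3S(Q)$ is a square of side less than $L/4$, so all cycles inside it are trivial.

A \emph{jump} is a shortest path between two vertices inside one selected square $3S(Q)$. It has length at most $12D_1R(Q)$. Consider closed walks whose steps are jumps or edges of $g$. One of them has a nontrivial edge sum, namely an Euler tour of a nontrivial component of $f+g$. Choose such a walk with the fewest steps.

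No two steps start at the same vertex. Otherwise the walk would split into two shorter closed walks, one of them nontrivial. It follows that no edge of $g$ is used twice as a step. Nor are there two jumps $u\to v$ and $u'\to v'$ in one square. Replacing them by $u\to v'$ and $u'\to v$ would change the sum by a trivial cycle, and again split the walk into two with fewer steps.

Let $Q_1,\dots,Q_n$ be the cells in which the walk jumps. Let $J$ be the sum of the jumps, and let $g'\subseteq g$ be the set of the other steps. Then $g+g'+J$ has the same boundary as $g$. By the minimality of $g$, we get $|g'|\le|J|\le12D_1\rho$. So the walk has length at most $24D_1\rho$. Being nontrivial, it has length at least $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:readout}]
For a given $\rho$, at most $L^22^{O(\rho)}$ sequences of late cells have a walk as in Lemma~\ref{lem:walk}. Indeed, there are $L^22^{O(\rho)}$ walks and at most $2^\rho$ ordered lists of scales with sum $\rho$. There are $2^{O(\rho)}$ ways to mark $n\le\rho$ positions on the walk in order. Given a scale and a marked vertex, there are $O(1)$ late cells $Q$ of that scale for which $3S(Q)$ contains the vertex.

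By Theorem~\ref{thm:main} and Lemma~\ref{lem:busy}, the readout fails with probability at most
\[
 T(p/p_0)^{(1/2-\eps)L}+L^2\sum_{\rho\ge L/(24D_1)}2^{O(\rho)}\,(2H^{28}p)^{\rho/R_0}.
\]
Take $\gamma=1/(24D_1R_0)$ and use $L^2\le4^L$. For a sufficiently small $p_1=p_1(\eps)$ and all $p\le p_1$, the bound is at most $T(p/p_1)^{\gamma L}$.
\end{proof}

\end{document}
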